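\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,microtype,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\theenumi}{\alph{enumi}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Fuk}{Fuk}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\RHom}{RHom}
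\DeclareMathOperator{\KS}{KS}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Blowups with vanishing Fukaya category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a closed symplectic manifold with integral symplectic class in which
every Lagrangian brane has vanishing Floer cohomology (Theorem \ref{main}). The
branes may be immersed and may carry arbitrary local systems and weakly bounding
cochains. Kontsevich's conjecture that quantum cohomology is the Hochschild
cohomology of the Fukaya category therefore fails for integral symplectic
manifolds, and admitting immersed Lagrangians does not repair it. The manifold is
an arbitrarily small blowup of a manifold $Y$ along a submanifold $Z$, where $Y$
and $Z$ both have non-zero Fukaya categories. The proof assigns to a brane
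coherent sheaves on an abelian surface with coefficients in a skew field, and shows
that their Chern characters vanish.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the effect on the Fukaya category of a small symplectic blowup
whose center has positive dimension. When the center is a point, Charest--Woodward
\cite{CW} found Floer-non-trivial tori near the exceptional divisor.
Venugopalan--Woodward--Xu \cite{VWX} then proved that these tori, together with
generators for a bulk deformation of the original manifold, split-generate the
Fukaya category of the blowup. They expected the same picture for general centers,
with new objects obtained by thickening Lagrangians in the center
\cite[Remark 1.6]{VWX}. We show that a blowup can instead remove every object.

We begin with the setting. A \emph{brane} in a closed symplectic manifold
$(X,\omega)$ is a closed immersed spin Lagrangian with a local system and a weakly
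bounding cochain, in the sense of Fukaya--Oh--Ohta--Ono \cite{FOOO} and
Akaho--Joyce \cite{AJ}. No condition of monotonicity, rationality or gradability is
imposed. Branes are the objects of the $\Z/2$-graded Fukaya category $\Fuk(X)$ over
the complex Novikov field, and there are open-closed and closed-open maps
\begin{equation}\label{occo}
HH_\bullet(\Fuk(X))\longrightarrow QH^\bullet(X)\longrightarrow HH^\bullet(\Fuk(X)).
\end{equation}
Kontsevich \cite{Ko} conjectured that the last two groups are isomorphic.
Abouzaid--Fukaya--Oh--Ohta--Ono \cite{AFOOO}, extending \cite{Ab10}, prove that both
maps are isomorphisms once the first one hits the unit. What remains of the
conjecture is thus a question of existence of branes.

\begin{theorem}\label{main}
{\rm (proved in Section \ref{sec:vanish})}
There is a closed symplectic manifold $(X,\omega)$ of dimension $24$, with
$[\omega]$ integral, such that $HF^\bullet(L,L)=0$ for every brane $L$ in $X$. In
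particular, the outer groups in \eqref{occo} vanish, and no collection of branes
satisfies the generation criterion for any non-zero summand of $QH^\bullet(X)$.
\end{theorem}

The manifold is explicit. It is a bundle over the four-torus whose fiber is a
product of five one-point blowups of $\CP^2$. The next result shows that blowing
up is what causes the vanishing.

\begin{theorem}\label{blowup}
{\rm (proved in Section \ref{sec:before})}
There are a closed symplectic manifold $Y$ with rational symplectic class and a
closed symplectic submanifold $Z\subset Y$, whose normal bundle is a sum of two
complex line bundles, with the following properties.
\begin{enumerate}
\item Both $Y$ and $Z$ contain embedded branes with non-zero Floer cohomology.
\item For every sufficiently small rational $\eps>0$, every brane in the
$\eps$-blowup of $Y$ along $Z$ has zero Floer cohomology.
\item $Y$ is obtained by four blowups from a manifold whose diagonal is
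split-generated by products of embedded branes.
\end{enumerate}
\end{theorem}

\begin{remark}
It has long been understood that an irrational symplectic class or a generic
B-field can leave few Lagrangians; see Kapustin--Orlov \cite{KO} for tori and
Sheridan--Smith \cite{SS} for K3 surfaces. For this reason Kontsevich's conjecture
is usually considered for rational symplectic classes and without B-field, as here.
Lagrangian torus fibrations with non-algebraic mirrors, to which Abouzaid's theorem
\cite{Ab21} applies, are not expected to satisfy the generation criterion either,
but their fibers are non-zero objects. We know of no earlier published example with
rational symplectic class in which all immersed branes vanish.
\end{remark}

\begin{remark}
On the closed-string side, Iritani \cite{Ir} and, in the symplectic category, Cai
\cite{Cai} decompose the quantum cohomology of a blowup into bulk-deformed copies of
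the quantum cohomologies of $Y$ and $Z$. Theorem \ref{blowup} does not exclude a
categorical version of this formula. It shows that the bulk deformations in such a
formula, however small, can destroy all objects of $\Fuk(Y)$ and of $\Fuk(Z)$. In
particular, no thickening of a Lagrangian in $Z$ gives a non-zero object.
\end{remark}

\begin{remark}
We use the de Rham model of Lagrangian Floer theory, and rely on Fukaya's theory of
immersed correspondences \cite{Fu}. Section \ref{sec:floer} states the results that
we need and explains how local coefficients enter them. The theorems concern
characteristic zero, with no bulk deformation or background class. Our examples
have fundamental group $\Z^4$, and the method does not decide the case of
projective varieties.
\end{remark}

\subsection{Outline of proof}

Sections \ref{sec:floer} and \ref{sec:torus} contain the general Floer theory and
the algebra. Sections \ref{sec:bundles} and \ref{sec:proof} apply them to blowups.
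Throughout,
\[
\Lambda=\Big\{\sum_{i\ge0}a_iq^{\lambda_i}\ \Big|\ a_i\in\C,\ \lambda_i\in\R,\
\lambda_i\to\infty\Big\}
\]
is the Novikov field, which is algebraically closed. We write $\Lambda_0$ and
$\Lambda_+$ for the elements of non-negative and of positive valuation, and put
$\partial=q\,d/dq$. Let $T=\R^4/\Z^4$ and $\Gamma=H_1(T;\Z)$.

\subsubsection{Reduction to the base}
Let $X\to T$ be a bundle with toric Fano fiber and Chern classes $c_a$. Each
critical point $z$ of the potential of the fiber singles out a level set of the
moment map, which is a Lagrangian correspondence between $X$ and $T$. In Section
\ref{sec:bundles} we show that the fiber squares of these level sets split-generate
the diagonal of $X$. So these correspondences detect all non-zero branes.

\subsubsection{A hidden B-field}
The level set is a non-trivial torus bundle over $T$, and the local system that $z$
defines on its fibers need not extend to a local system of finite rank. The
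obstruction is essentially the class $B=\sum c_a\log z_a$, which acts as a B-field
on $T$. This class is familiar from Brown's mirror theorem for toric bundles
\cite{Br} and from equivariant Floer theory \cite{Te,LLL}. For $\CP^2$ the $z_a$ are
monomials in $q$ and do no harm. After blowing up they are not monomials, and five
blowups of different sizes make $B$ generic, although $[\omega]$ stays rational. We
extend the local system over a skew field $D$, a completed quantum torus. Each brane
in $X$ then gives a $D$-linear module over the undeformed Fukaya category of $T$.

\subsubsection{Vanishing of the module}
By Abouzaid--Smith \cite{AS}, this module is a periodic complex of coherent sheaves
with coefficients in $D$ on an abelian surface. The class of the whole complex
carries no information, since the even and odd parts may cancel. We therefore study
a single cohomology sheaf. Its Chern character $v\in H^2(T;\Lambda)$ is non-zero if
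the sheaf is. Differentiating in $q$ shows that $v$ is orthogonal to a combination
of the symplectic class and $\partial B$. Riemann--Roch over $D$ and over
$D^{\rm op}\otimes D$ shows that $v$ does not depend on $q$. For generic $B$ these
facts force $v=0$. Voisin \cite{Vo} and Huybrechts--Macr\`i--Stellari \cite{HMS}
used the scarcity of sheaves on generic non-algebraic deformations in a similar
spirit.

\section{Fukaya categories and correspondences}\label{sec:floer}

In this section we collect the Floer theory used later and introduce the skew
field.

\subsection{Branes and correspondences}

Let $M$ be a closed symplectic manifold. A brane $L$ consists of a closed, cleanly
self-intersecting Lagrangian immersion with a spin structure, a local system of free
$\Lambda_0$-modules of finite rank, and an odd Floer cochain $b$ of positive
valuation with
\[
\sum_{k\ge0}m_k(b,\dots,b)=w(L)\cdot 1 .
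\]
The scalar $w(L)$ is the \emph{potential}. The cochain $b$ may have components at
the self-intersections. Floer cohomology is taken over $\Lambda$. We write
$L\cong0$ if $HF^\bullet(L,L)=0$, that is, if the unit is exact. A
\emph{correspondence} from $M_1$ to $M_2$ is a brane in $M_1^-\times M_2$, whose spin
structure is taken relative to $TM_1$ as in \cite{Fu}. Only finitely many Lagrangians
occur in any one argument. We make them clean, and make the required fiber products
transverse, by small Hamiltonian isotopies of the arbitrary branes involved.

\begin{theorem}[Fukaya \cite{Fu}]\label{fukaya}\hfill
\begin{enumerate}
\item Branes with a given potential form a unital $A_\infty$ category, independent
of auxiliary choices up to homotopy equivalence. Hamiltonian isotopic branes are
isomorphic.
\item Branes $L_1,L_2$ and a correspondence $C$ between their ambient manifolds
define an $A_\infty$ tri-module $CF^\bullet(L_1,C,L_2)$, by counts of quilted strips.
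The geometric composition $C\circ L_1$ is a brane with potential $w(C)+w(L_1)$,
depending bi-functorially on $C$ and $L_1$, and
\[
CF^\bullet(L_1,C,-)\simeq CF^\bullet(C\circ L_1,-).
\]
Its bounding cochain is the unique one for which the canonical $0$-form
$\mathbf 1\in CF^0(L_1,C,C\circ L_1)$ is closed.
\item Correspondences compose by the same construction. Composition is an
associative bi-functor, and $(C'\circ C)\circ L\cong C'\circ(C\circ L)$.
\item The diagonal $\Delta_M$ acts as the identity. Products of branes satisfy the
K\"unneth theorem; in particular
\[
CF^\bullet(L_1,K\times K',L_2)\simeq CF^\bullet(L_1,K)\otimes CF^\bullet(K',L_2).
\]
\end{enumerate}
\end{theorem}

See \cite[Theorems 1.3, 1.5, 1.7, 1.8, 1.10]{Fu} and the sections of that paper on
independence of choices and on the K\"unneth theorem. The results there are written
for potential zero. The case of weakly bounding cochains follows by subtracting
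$w\cdot1$ from each $m_0$, which strict unitality permits; see also
\cite[Section 2]{LLL}. If $w(L)\ne w(K)$, the differential of $CF^\bullet(L,K)$
squares to a non-zero scalar, so that $CF^\bullet(L,K)$ is contractible. We also use
Poincar\'e duality \cite[Theorem 1.1]{AFOOO}: the product followed by the trace on
$HF^\bullet(L,L)$ is a perfect pairing between $HF^\bullet(L,K)$ and
$HF^\bullet(K,L)$.

\subsection{A skew field}

Let $B=(B_{ij})$ be an antisymmetric $r\times r$ matrix with entries in $\Lambda_+$.
Let $\Bbbk=\C((x_1))\cdots((x_r))$, with its commuting derivations
$\delta_i=x_i\,d/dx_i$. Define $D_B$ to be the space of series $\sum f_iq^{\lambda_i}$
with $f_i\in\Bbbk$ and $\lambda_i\to\infty$, equipped with the Moyal product
\[
f*g=\operatorname{mult}\circ\exp\Big(\tfrac12\sum_{i,j}B_{ij}\,\delta_i\otimes
\delta_j\Big)(f\otimes g).
\]
The sum converges $q$-adically and defines an associative $\Lambda$-algebra, on
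which the $\delta_i$ are derivations. We have $x_i*x_j=e^{B_{ij}}x_j*x_i$ and
$D_B^{\rm op}=D_{-B}$. Let $\tau:D_B\to\Lambda$ take the constant term in
$x_1,\dots,x_r$.

\begin{lemma}\label{skew}
The algebra $D=D_B$ is a skew field, and $\tau$ is a trace with $\tau(1)=1$. If $e$
is an idempotent matrix over $D^{\rm op}\otimes_\Lambda D$, then
$(\tau\otimes\tau)(\operatorname{tr}e)$ is an integer.
\end{lemma}

\begin{proof}
The leading coefficient of $f*g$ is the product of the leading coefficients in the
field $\Bbbk$. A geometric series therefore inverts any non-zero element. Since
$\tau\circ\delta_i=0$, integration by parts and the antisymmetry of $B$ give
$\tau(f*g)=\tau(fg)$, so $\tau$ is a trace. Using $x_1,\dots,x_r$ for one factor and
$x_{r+1},\dots,x_{2r}$ for the other defines a trace-preserving homomorphism
$D^{\rm op}\otimes D\to D_{(-B)\oplus B}$. Over the latter skew field, $e$ is
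conjugate to a diagonal matrix of zeros and ones.
\end{proof}

From now on $r=4$. We regard $B$ as an element of $H^2(T;\Lambda_+)$, and for
$\xi\in H^1(T;\C)$ we put $\delta_\xi=\sum\xi_i\delta_i$. Thus
$\delta_\xi x^\gamma=\xi(\gamma)x^\gamma$ for $\gamma\in\Gamma$. Let $D_0\subset D$
be the subring of series with non-negative exponents.

\subsection{Local coefficients}\label{sec:coeff}

We use Theorem \ref{fukaya} with complex coefficients and with local systems whose
fibers are complete modules over $\Lambda_0$ or $D_0$. A \emph{$D$-brane} carries a
local system of free $D_0$-modules of finite rank. Floer cochains between $D$-branes,
including bounding cochains, take values in $D$-linear maps. A correspondence with
a local system of $D_0$-modules takes branes to $D$-branes. If $D_0$ acts on the
opposite side, then by tensoring over $D_0$ it also takes $D$-branes to branes, whose
local systems now have infinite rank over $\Lambda_0$. For these we use continuous
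homomorphisms.

Local systems do not appear in \cite{Fu}, but they change none of its moduli spaces
or perturbations. Each operation there is a sum, over moduli spaces of polygons or
quilts, of pull-backs and push-forwards of differential forms. One inserts the
parallel transports along the boundary arcs and seams, tensored over the appropriate
ring. This factor depends only on the homotopy classes of the arcs, so it is a flat
section on each Kuranishi chart. It is multiplicative when a curve breaks, and it is
unchanged when a marked point is forgotten. Hence Stokes' theorem yields the same
relations as in the untwisted case, including unitality. All holonomies preserve
the valuation, so the sums converge by Gromov compactness, and the inductions on
energy that produce bounding cochains and homotopy inverses apply unchanged.

\section{Modules over the Fukaya category of the four-torus}\label{sec:torus}

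In this section we prove the algebraic vanishing theorem on which the paper rests.

\subsection{Hochschild (co)homology}

Let $\cA$ be an $A_\infty$ category over $\Lambda$. For each module $\cM$ there is a
ring homomorphism
\[
HH^\bullet(\cA)\to\Ext^\bullet(\cM,\cM),\qquad \theta\mapsto\theta_\cM .
\]
Choose bases of the morphism spaces and apply $\partial$ to the structure constants
of $\cA$. The result is a cocycle, whose class $\KS(\cA)\in HH^2(\cA)$ is the
\emph{Kodaira--Spencer class}; see \cite{PS,She}. It classifies the first-order
deformation obtained by base change along $f\mapsto f+\varepsilon\,\partial f$, where
$\varepsilon^2=0$. So it is Morita invariant and additive under tensor products. Every
module deforms by the same base change, and therefore
\begin{equation}\label{kszero}
\KS(\cA)_\cM=0\quad\text{for all }\cM .
\end{equation}
Explicitly, applying $\partial$ to the module equations shows that the derivative of
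the structure constants of $\cM$ is a primitive for $\KS(\cA)_\cM$.

Now let $\cC$ be smooth and proper. The Mukai pairing $\langle\ ,\ \rangle$ on
$HH_\bullet(\cC)$ is the map induced on Hochschild homology by the functor
$\Perf(\cC^{\rm op}\otimes\cC)\to\Perf(\Lambda)$ that the diagonal bimodule defines.
It is non-degenerate, and cap product with a Hochschild cohomology class is
self-adjoint up to a sign depending on degrees \cite{Shk,She}. Let $R$ be $\Lambda$
or $D$. A perfect $\cC\otimes R$-module $\cH$ has a Chern character
\[
\ch(\cH)\in HH_0(\cC\otimes R)=\bigoplus_i HH_{-i}(\cC)\otimes HH_i(R).
\]
Applying $\tau$ to the summand $i=0$ gives a class $\ch_\tau(\cH)\in HH_0(\cC)$.

\begin{lemma}\label{rr}
Let $\cH$ be a perfect $\cC\otimes R$-module.
\begin{enumerate}
\item If $\theta\in HH^\bullet(\cC)$ and $(\theta\otimes1)_\cH=0$, then
$\theta\cap\ch_\tau(\cH)=0$.
\item For $K\in\Perf(\cC)$ we have
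$\langle\ch(K),\ch_\tau(\cH)\rangle=\sum_i(-1)^i\dim_R\Ext^i_\cC(K,\cH)$.
\item The number $\langle\ch_\tau(\cH),\ch_\tau(\cH)\rangle$ is an integer.
\end{enumerate}
\end{lemma}

\begin{proof}
In the Hochschild complex of $\Perf(\cC\otimes R)$, the class $\ch(\cH)$ is
represented by the chain $\id_\cH$ of length zero. Its cap product with
$\theta\otimes1$ is represented by $(\theta\otimes1)_\cH$. This gives (a).

Let $\cH'$ be perfect over $\cC\otimes R'$. Then $\RHom_\cC(\cH',\cH)$ is perfect over
$R'^{\rm op}\otimes R$. It is the image of $\cH'^\vee\otimes\cH$ under the functor
defining the Mukai pairing, tensored with $R'^{\rm op}\otimes R$. Naturality of the
Chern character and of the K\"unneth isomorphism gives, as in Shklyarov's proof of
Riemann--Roch \cite{Shk},
\[
\langle\ch_\tau(\cH'),\ch_\tau(\cH)\rangle=(\tau\otimes\tau)\,\ch\RHom_\cC(\cH',\cH).
\]
The right side is an alternating sum of traces of idempotent matrices. Taking
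$R'=\Lambda$ gives (b). Taking $R'=R$ gives (c), by Lemma \ref{skew}.
\end{proof}

\subsection{The category of the torus}

Let $\sigma$ be a constant symplectic form on $T$ with rational periods. In a suitable
integral basis, $(T,\sigma)$ is a product of two-tori of areas $a$ and $a'$. Let
$K_1,\dots,K_4$ be the products of their meridians and longitudes, and let $\cC$ be
the $\Z$-graded Fukaya category with these four objects. By a \emph{linear
Lagrangian} we mean a Lagrangian subtorus of $T$. Such a subtorus $K$ bounds no
non-constant holomorphic disks, so $HF^\bullet(K,K)=H^\bullet(K;\Lambda)$ as a ring.

\begin{theorem}[Abouzaid--Smith \cite{AS}]\label{as}
The diagonal of $T$ is split-generated by the branes $K_i\times K_j$. In particular
every linear Lagrangian defines an object of $\Perf(\cC)$. Moreover $\Perf(\cC)$ is
equivalent to the derived category of the abelian surface $A=E_a\times E_{a'}$, where
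$E_a$ is the Tate curve over $\Lambda$ with parameter $q^a$.
\end{theorem}

The corresponding statements for a single two-torus are in \cite{AS}, which builds
on \cite{PZ}. The statement above is their tensor product, by Theorem
\ref{fukaya}(d). In particular $\cC$ is smooth and proper.

For $\xi\in H^1(T;\C)$, let $U_\xi$ be the local system on $T$ with fiber
$\C[\varepsilon]/\varepsilon^2$ and holonomy $1+\varepsilon\xi$. It is an extension
of the trivial local system by itself. Tensoring with $U_\xi$ is thus an extension of
the identity functor of $\cC$ by itself, and we denote its class by
$\alpha(\xi)\in HH^1(\cC)$. On a linear Lagrangian $K$ it acts by
\begin{equation}\label{restrict}
\alpha(\xi)_K=\xi|_K\in HF^1(K,K).
\end{equation}

\begin{lemma}\label{hh}\hfill
\begin{enumerate}
\item The map $\alpha$ extends to a ring isomorphism
$H^\bullet(T;\Lambda)\cong HH^\bullet(\cC)$.
\item $\KS(\cC)=\lambda\,\alpha(\sigma)$ for some $\lambda\in\C^\times$.
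\item There is an identification $HH_0(\cC)\cong H^2(T;\Lambda)$ under which the
Mukai pairing is $\int_Tv\wedge v'$. For $\kappa\in H^2(T;\Lambda)$ we have
$\alpha(\kappa)\cap v=0$ if and only if $\kappa\wedge v=0$. For every linear
Lagrangian $K$ we have $\ch(K)\in\C^\times\cdot\PD[K]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The Hochschild cohomology of an elliptic curve is an exterior algebra on two
generators of degree one. So $HH^\bullet(\cC)$ is the exterior algebra on the
four-dimensional space $HH^1(\cC)$. By \eqref{restrict}, the $\Lambda$-linear
extension of $\alpha$ is injective in degree one, hence bijective.

(b) For the two-torus of unit area write $\KS=\lambda(q)\alpha(\vol)$ with
$\lambda\in\Lambda$. This class is the image of the classical Kodaira--Spencer class
of the Tate curve (see \cite{PS}). The $j$-invariant is not constant, so
$\lambda\neq0$. The substitution $q\mapsto q^a$ changes the area to $a$. Hence
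\[
\KS(\cC)=a\,\lambda(q^a)\,\alpha(\vol_1)+a'\lambda(q^{a'})\,\alpha(\vol_2).
\]
Apply this with $(a,a')=(1,2)$ to a linear Lagrangian $K$ with $\vol_1|_K\neq0$.
Since $\vol_1|_K=-2\vol_2|_K$, equations \eqref{kszero} and \eqref{restrict} give
$\lambda(q)=\lambda(q^2)$. The set of exponents of $\lambda$ is then invariant under
halving and has no accumulation point. So $\lambda$ is constant.

(c) The canonical bundle of $A$ is trivial, so $HH_\bullet(\cC)$ is free over
$HH^\bullet(\cC)$ on one generator $\Omega\in HH_2(\cC)$. Identify $v$ with
$\alpha(v)\cap\Omega$. By self-adjointness and non-degeneracy, the Mukai pairing is a
non-zero multiple of $\int v\wedge v'$. We rescale $\Omega$ to make the multiple one.

If $\xi|_K=0$, then $\xi\wedge\ch(K)=0$ by \eqref{restrict} and Lemma \ref{rr}(a).
Hence $\ch(K)=m_K\PD[K]$ with $m_K\in\Lambda$. For transverse $K$ and $K'$, the Euler
characteristic of $HF^\bullet(K,K')$ is $\pm[K]\cdot[K']\neq0$, so $m_Km_{K'}=\pm1$.
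Every $K$ belongs to a pairwise transverse triple of linear Lagrangians. Thus
$m_K^2=\pm1$.
\end{proof}

\subsection{The vanishing theorem}

\begin{definition}
Let $B\in H^2(T;\Lambda_+)$ and $D=D_B$.
\begin{enumerate}
\item The pair $(\sigma,B)$ is \emph{generic} if $v=0$ is the only class in
$H^2(T;\C)$ with $v\wedge\sigma=0$ and $v\wedge B=0$.
\item A $\cC\otimes D$-module $\cM$ is \emph{equivariant} if
$(\alpha(\xi)\otimes1)_\cM=\pm(1\otimes[\delta_\xi])_\cM$ for all
$\xi\in H^1(T;\C)$, with a sign independent of $\xi$.
\end{enumerate}
\end{definition}

Genericity is unchanged when $B$ is replaced by $-B$, so it does not matter on which
side $D$ acts.

\begin{theorem}\label{vanishing}
Suppose that $(\sigma,B)$ is generic. Let $\cM$ be an equivariant $\Z/2$-graded
$\cC\otimes D$-module such that each $\cM(K_i)$ has finite-dimensional cohomology
over $D$. Then $\cM$ is acyclic.
\end{theorem}

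\begin{proof}
Regard $\cM$ as an unbounded, two-periodic $\Z$-graded module. Write
$\cO_D=\cO_A\otimes_\Lambda D$. The sum $\mathcal G$ of the objects mirror to the
$K_i$ is a compact generator for quasi-coherent sheaves on $A$. Hence
$\mathcal G\otimes D$ is a compact generator for quasi-coherent $\cO_D$-modules. This
identifies their derived category with that of $\cC\otimes D$-modules.

\medskip\noindent
\emph{Step One. Each cohomology sheaf $\cH$ of $\cM$ is coherent and perfect.}
Locally $\cO_D$ is a quotient of a polynomial ring in central variables over a skew
field, so it is Noetherian. Since $\cC$ is smooth, any module $\mathcal N$ is a
retract of a finite iterated cone of shifts of the modules
$K_i\otimes_\Lambda\mathcal N(K_j)$. For $\mathcal N=\cM$ these have coherent
cohomology in each degree, and therefore so does $\cM$.

Serre's theorems on finiteness, vanishing and global generation hold for coherent
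$\cO_D$-modules. Indeed the usual proofs use only the Noetherian property and the
cohomology of the sheaves $\cO(k)\otimes D$ on projective space. So each $\cH(K_j)$
has finite-dimensional total cohomology over $D$. Taking $\mathcal N=\cH$ above shows
that $\cH$ is perfect. Put
\[
v=\ch_\tau(\cH)\in H^2(T;\Lambda).
\]

\medskip\noindent
\emph{Step Two. The sheaf $\cH$ is equivariant.}
Let $\theta\in HH^1(\cC\otimes D)$ satisfy $\theta_\cM=0$. It defines an exact
triangle of functors $\id\to\Theta\to\id\to\id[1]$. As an extension of $t$-exact
functors, $\Theta$ is $t$-exact. The triangle splits on $\cM$. Taking cohomology
sheaves, we find that $0\to\cH\to\Theta\cH\to\cH\to0$ splits. So $\theta_\cH=0$.

\medskip\noindent
\emph{Step Three. We have $(\lambda\sigma\pm\partial B)\wedge v=0$.}
Let $\partial$ act on $D$ coefficientwise. The formula for the product gives
\[
\partial(f*g)-\partial f*g-f*\partial g=\tfrac12\sum_{i,j}\partial B_{ij}\,
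\delta_if*\delta_jg .
\]
Hence $\KS(D)=\pm\sum_{i<j}\partial B_{ij}[\delta_i][\delta_j]$. By Step Two,
$1\otimes\KS(D)$ acts on $\cH$ in the same way as $\pm\alpha(\partial B)\otimes1$.
Apply \eqref{kszero} to $\cC\otimes D$. With Lemma \ref{hh}(b), it shows that
$\alpha(\lambda\sigma\pm\partial B)\otimes1$ acts on $\cH$ by zero. The claim follows
from Lemmas \ref{rr}(a) and \ref{hh}(c).

\medskip\noindent
\emph{Step Four. The class $v$ lies in $H^2(T;\C)$.}
Write $v=v_0+f\sigma$ with $v_0\wedge\sigma=0$ and $f\in\Lambda$. The classes of
linear Lagrangians span the orthogonal complement of $\sigma$, on which the wedge
pairing is non-degenerate. By Lemmas \ref{rr}(b) and \ref{hh}(c), $v_0$ pairs with
each of them to a complex number. So $v_0\in H^2(T;\C)$. By Lemma \ref{rr}(c),
\[
\int_Tv_0^2+f^2\int_T\sigma^2\in\Z .
\]
Thus $f^2\in\C$, and so $f\in\C$.

\medskip\noindent
\emph{Step Five. The sheaf $\cH$ is zero.}
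By Step Four, $\int\sigma\wedge v$ lies in $\C$, while
$\int\partial B\wedge v=\partial\int B\wedge v$ lies in $\Lambda_+$. By Step Three
both vanish. The operator $\partial$ is injective on $\Lambda_+$, so $B\wedge v=0$,
and genericity gives $v=0$. Lemma \ref{rr}(b) now shows that $\cH(k)$ has Euler
characteristic zero over $D$ for every $k$. For large $k$ this sheaf has no higher
cohomology and is generated by its sections. Hence $\cH=0$.
\end{proof}

\section{Fukaya categories of toric bundles}\label{sec:bundles}

In this section we construct the manifolds and resolve their diagonals.

\subsection{The geometry of the bundles}

Let $t_1,\dots,t_4$ be the coordinates on $T$, and write $dt_{ij}=dt_i\wedge dt_j$.
Put
\[
(c_1,\dots,c_5)=6\,(dt_{14},\ dt_{23},\ dt_{24},\ dt_{34},\ dt_{13}).
\]
Fix distinct rational numbers $\eps_1,\dots,\eps_5\in(0,2/9)$. For each $a$, let $F_a$
be one of the following toric manifolds: the plane $\CP^2$, with moment polytope
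$\{u_a,u_a'\ge0,\ u_a+u_a'\le1\}$; its blowup, cut out by $u_a+u_a'\ge\eps_a$; or a
point, in which case the index $a$ is omitted below. The product $F=\prod F_a$ is a
toric Fano manifold. Denote its torus by $G$ and its moment map by $\mu$.

Let $P\to T$ be a principal $G$-bundle with a connection $\eta$ whose curvature $c$
has components $(c_a,0)$ in the $a$-th factor. Define
\[
\pi:X=P\times_GF\to T .
\]
For an integer $N$, the form $N(dt_{12}+dt_{34})+\omega_F+d\langle\mu,\eta\rangle$ on
$P\times F$ descends to a closed form $\omega$ on $X$, with rational cohomology class.
The horizontal and vertical subspaces are $\omega$-orthogonal. At a point where
$\mu=u$, the horizontal part of $\omega$ is
\begin{equation}\label{sigmau}
\sigma_u=N(dt_{12}+dt_{34})+\sum_au_ac_a .
\end{equation}
Take $N$ large, independently of the $\eps_a$. Then every $\sigma_u$ is symplectic,
and so is $\omega$. Moreover we can choose $\sigma_u$-compatible linear complex
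structures $J_u$, smooth in $u$, such that every $\sigma_u$ tames every $J_{u'}$. We
give $X$ the compatible almost complex structure that is standard on the fibers and
equal to $J_\mu$ on the horizontal subspaces. Let $T_u$ denote $(T,\sigma_u,J_u)$.

Replacing a factor $\CP^2$ by its blowup replaces $X$ by a symplectic cut. This cut is
the $\eps_a$-blowup along the submanifold $\{u_a=u_a'=0\}$. That submanifold is the
bundle in which $F_a$ is a point, and its normal bundle is a sum of two line bundles.

\subsection{The critical points}

For $u$ in the interior of the polytope let $O_u\subset F$ be the corresponding
orbit, with its standard spin structure. Write $z=q^uy$, where $y$ is the holonomy of
a rank one local system on $O_u$, and call the resulting brane $O_z$. By Cho--Oh
\cite{CO} and Cho \cite{Cho} (see also \cite{FOOOt}), non-constant holomorphic disks
on $O_u$ have Maslov index at least two. The potential of $O_z$ is $W(z)=\sum W_a$,
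where
\[
W_a=z_a+z_a'+\frac{q}{z_az_a'}+q^{-\eps_a}z_az_a',
\]
and the last term is absent if $F_a=\CP^2$. At a critical point,
$HF^\bullet(O_z,O_z)$ is the Clifford algebra of the Hessian of $W$.

\begin{lemma}\label{critical}
The function $W$ has $\dim H^\bullet(F)$ critical points. They are non-degenerate, and
their valuations $u$ are rational interior points of the polytope. At each of them
\[
z_a=z_a'=\zeta_a\,q^{u_a}e^{\beta_a},\qquad\zeta_a^6=1,\quad\beta_a\in\Lambda_+ .
\]
If $F_a=\CP^2$ then $\beta_a=0$. The elements $\beta_a$ belonging to the blown-up
factors are linearly independent over $\C$.
\end{lemma}

\begin{proof}
Consider one factor and drop the index. The critical points are $z=z'=s$, where
$s^3=q$ for the plane and
\[
s^3+q^{-\eps}s^4=q
\]
for the blowup. The four solutions of the latter equation are
\[
s=\zeta q^{1/3}\big(1-\tfrac13\zeta q^{1/3-\eps}+\cdots\big)\quad(\zeta^3=1),
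\qquad s=-q^{\eps}\big(1+q^{1-3\eps}+\cdots\big).
\]
In logarithmic coordinates the Hessian determinant has leading term $3s^2$ for the
plane and for the first three solutions, and $-s^2$ for the fourth. For a blown-up
factor, the valuation of $\beta_a$ is either $1/3-\eps_a\in(1/9,1/3)$ or
$1-3\eps_a\in(1/3,1)$. These valuations are distinct for distinct $a$, which gives
the linear independence.
\end{proof}

\begin{lemma}\label{fiber}
In $F^-\times F$, the diagonal $\Delta_F$ is a retract of a finite sum of shifts of the
branes $O_z^\vee\times O_z$, where $z$ ranges over the critical points and $O_z^\vee$
carries the dual local system.
\end{lemma}

\begin{proof}
The endomorphism algebra of $O_z^\vee\times O_z$ is a non-degenerate Clifford algebra
on an even number of generators, hence a graded matrix algebra. After splitting
idempotents, this brane is therefore a sum of shifts of one object $S_z$ with
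endomorphism algebra $\Lambda$. The $S_z$ are mutually orthogonal, since distinct $z$
give disjoint tori or distinct local systems. We have
\[
HF^\bullet(\Delta_F,O_z^\vee\times O_z)\cong HF^\bullet(O_z,O_z)\neq0 .
\]
By Poincar\'e duality some composition $S_z\to\Delta_F\to S_z$ is non-zero. So
$\Delta_F$ has a direct summand which is a sum of one shift of each $S_z$. The
endomorphism algebra of $\Delta_F$ has dimension at most $\dim H^\bullet(F)$, which is
the number of critical points. Hence the complementary summand is zero.
\end{proof}

\subsection{Vertical curves}\label{sec:vertical}

Let $z=q^uy$ be a critical point. The level set $P_u=\mu^{-1}(u)\subset X$ is a
principal $G$-bundle isomorphic to $P$, and $\omega|_{P_u}=\pi^*\sigma_u$. So $P_u$
embeds as a Lagrangian in $X^-\times T_u$ and in $T_u^-\times X$. We give it the spin
structure defined by its invariant framing. The two correspondences compose
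transversely to the embedded Lagrangian
\[
\Pi_u=P_u\times_TP_u\subset X^-\times X .
\]
The map $(p,g)\mapsto(p,pg)$ identifies $\Pi_u$ with $P_u\times G$. Let $\Pi_z$ be
$\Pi_u$ with the pull-back of the local system $y$ from $G$. It meets $\Delta_X$
cleanly along $P_u$, and its fiber over a point of $T$ is $O_z^\vee\times O_z$. For a
linear Lagrangian $K\subset T_u$ we also have the Lagrangian
$\widehat K=P_u|_K\subset X$.

Consider a holomorphic polygon or quilt whose boundary and seam conditions are taken
from the diagonals, the $P_u$, the $\Pi_u$, and a single pair $K,\widehat K$. Project it
to $T$ and glue along the seams. The result is a sphere, or a disk with boundary on $K$.
Its $\sigma_u$-area is zero, because $\pi_2(T)=\pi_2(T,K)=0$. Since $\sigma_u$ tames all
the horizontal complex structures, the projection is constant. We say that the curve
is \emph{vertical}.

A vertical disk or strip, or a vertical quilt of the kind that determines a
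composition in Theorem \ref{fukaya}, unfolds to spheres in $F$ and disks with boundary
on an orbit $O_u$. Unless it is constant, its Maslov index is therefore at least two.
Counting degrees of differential forms gives the following.
\begin{itemize}
\item The curvature $m_0$ of each of these Lagrangians is a $0$-form computed in the
fiber. If the holonomy along the fibers is scalar, the Lagrangian is a brane with
$b=0$. We always use this bounding cochain.
\item The form $\mathbf 1$ of Theorem \ref{fukaya}(b) is closed for $b=0$, since the
non-constant contributions have negative degree. So compositions among these branes
again have $b=0$. For the same reason, a change of Kuranishi structures and
perturbations preserves $b=0$.
\item The Floer differential between two of these branes is the de Rham differential
plus terms that lower the degree.
\end{itemize}

\begin{lemma}\label{local}
Consider either the Lagrangians $\Delta_X$ and $\Pi_u$, which fiber over $S=T$, or one
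Lagrangian $\widehat K$, which fibers over $S=K$. Their Fukaya category can be defined
so that the following holds.
\begin{enumerate}
\item For each open $V\subset S$, the forms defined over $V$ form an $A_\infty$
category, and restriction to a smaller open set commutes with the operations.
\item Restriction to the fiber over $t\in V$ is a strict unital functor to the Fukaya
category of the fiber. It is a quasi-isomorphism on morphism complexes if $V$ is
contractible.
\end{enumerate}
\end{lemma}

\begin{proof}
At a vertical curve the linearized operator preserves vertical vector fields. The
quotient is a Cauchy--Riemann operator on a trivial bundle, with constant boundary
condition $T_tS$, and it has index $\dim S$. By the area argument above, its kernel
consists of the constants. So it is surjective, and its kernel evaluates onto $T_tS$.

We may therefore build all Kuranishi charts from obstruction spaces of vertical
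$(0,1)$-forms, keeping the output evaluation map submersive. Solutions of the thickened
equation satisfy the unperturbed equation in the horizontal direction, so they are
still vertical. Each chart thus maps to $S$, and all evaluation maps commute with the
projections to $S$. Pull-back and push-forward are then local on $S$, which gives (a).

The perturbed zero sets submerse onto $S$, because the output evaluation map is
submersive on them. Hence the charts and perturbations restrict to charts and
perturbations for the moduli spaces of the fiber. Push-forward commutes with this
restriction, which gives the functor in (b). For contractible $V$ it is a
quasi-isomorphism modulo $\Lambda_+$, by homotopy invariance of de Rham cohomology.
By completeness of the energy filtration it is a quasi-isomorphism.
\end{proof}

\subsection{Split-generation of the diagonal}

A local system is \emph{unipotent} if it is a finite iterated extension of trivial
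local systems of rank one. The following result is related to work of Evans--Lekili
\cite{EL}, who express the analogous Lagrangian in the square of a monotone Hamiltonian
$G$-manifold as a Koszul complex built from the diagonal.

\begin{proposition}\label{diagonal}
The diagonal $\Delta_X$ is split-generated by finitely many branes $\Pi_z\otimes U$,
where $z$ is a critical point and $U$ is a unipotent complex local system pulled back
from $T$.
\end{proposition}

\begin{proof}
We work with twisted complexes built from $\Delta_X$ and the $\Pi_z\otimes U$, in the
model of Lemma \ref{local}. For two such complexes $C$ and $C'$, the Floer cohomology
groups of the fibers form a local system $\cV(C,C')$ on $T$. A finite good cover and a
partition of unity give a spectral sequence
\begin{equation}\label{leray}
H^p(T;\cV(C,C'))\Longrightarrow HF^\bullet(C,C'),
\end{equation}
whose edge map is restriction to the fibers. Fix $t\in T$.

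\medskip\noindent
\emph{Step One. Each $\cV(C,C')$ is unipotent.}
By long exact sequences we may assume that $C$ and $C'$ are among $\Delta_X$ and the
$\Pi_z$. The filtration by Maslov index gives Oh's spectral sequence \cite{Oh}, which is
compatible with restriction and converges after finitely many pages. Its first page is
the cohomology of the fiber of $C\cap C'$, with local coefficients. This vanishes for
$(\Pi_z,\Pi_{z'})$ with $z\neq z'$. In the other cases the coefficients are trivial,
and so is the monodromy, because $G$ is connected.

\medskip\noindent
\emph{Step Two. Every morphism $s:(\Pi_z)_t\to C_t$ in the fiber factors through the
restriction of a global morphism $\Pi_z\otimes U\to C$.}
Let $\cP=\bigcup\cP_m$ be the space of complex polynomial functions on $\Gamma$,
filtered by degree. Each $\cP_m$ is a unipotent representation of $\Gamma$. The
difference operator on polynomials in one variable is surjective, with kernel the
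constants. So $H^p(T;\cP)$ is $\C$ for $p=0$ and vanishes for $p>0$. By induction on
the rank, for unipotent $\cV$ the groups $H^p(T;\cP\otimes\cV)$ vanish for $p>0$, and
evaluation at $0\in\Gamma$ identifies $H^0(T;\cP\otimes\cV)$ with $\cV_t$. The direct
limit of the spectral sequences \eqref{leray} therefore gives
\[
\varinjlim_mHF^\bullet(\Pi_z\otimes\cP_m^\vee,C)\cong\cV(\Pi_z,C)_t .
\]
The isomorphism restricts a morphism to the fiber and composes it with the inclusion
of the vector ``evaluation at $0$'' in $\cP_m^\vee$. Take $U=\cP_m^\vee$ with $m$
large.

\medskip\noindent
\emph{Step Three. Construction of a tower.}
Put $C_0=\Delta_X$. Suppose that $(C_j)_t$ is a retract of a finite sum of shifts of the
$(\Pi_z)_t$. For $j=0$ this is Lemma \ref{fiber}. By Step Two there are a finite sum
$N_j$ of shifts of branes $\Pi_z\otimes U$ and a morphism $N_j\to C_j$ that is split
surjective on the fiber. Complete it to an exact triangle
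\[
N_j\longrightarrow C_j\xrightarrow{\ f_j\ }C_{j+1}\longrightarrow N_j[1].
\]
Then $f_j$ vanishes on the fiber over $t$, and hence on every fiber. Also
$(C_{j+1})_t$ is a retract of $(N_j)_t[1]$, so the construction continues.

\medskip\noindent
\emph{Step Four. The composition $f_4\circ\dots\circ f_0$ is zero.}
This is the Lusternik--Schnirelmann argument. Cover $T$ by open sets
$V_0,\dots,V_4$, each a finite disjoint union of contractible open sets. For example,
take the open stars of the barycenters of the $j$-simplices in a barycentric
subdivision. By Lemma \ref{local}(b), a cocycle representing $f_j$ equals $m_1(h_j)$
over $V_j$ for some $h_j$. Choose cutoff functions $\chi_j$, supported in $V_j$ and
equal to one on open sets $V_j'$ that still cover $T$. Subtracting $m_1(\chi_jh_j)$
gives a representative of $f_j$ that vanishes over $V_j'$. By Lemma \ref{local}(a), the
product of these five representatives vanishes everywhere.

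Hence $\Delta_X$ is a retract of the shifted cone of $C_0\to C_5$, which is an
iterated cone of $N_0,\dots,N_4$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Local systems on the level sets}

Fix a critical point $z=q^uy$. The group $\pi_1(P_u)$ is generated by the central
subgroup $\pi_1(G)$ and by lifts $g_1,\dots,g_4$ of the basis $e_1,\dots,e_4$ of
$\Gamma$. The relations are $[g_i,g_j]=\pm c(e_i,e_j)$, with one overall sign. With
the same sign, and in the notation of Lemma \ref{critical}, put
\begin{equation}\label{bz}
B_z=\pm\sum_a\beta_ac_a\in H^2(T;\Lambda_+),\qquad D=D_{B_z}.
\end{equation}
Each $c_a$ is divisible by six, so the roots of unity $\zeta_a$ drop out and
$y^{\pm c(e_i,e_j)}=\exp B_z(e_i,e_j)$. This is the commutator of $x_i$ and $x_j$ in
$D$. Hence there is a homomorphism
\[
\rho:\pi_1(P_u)\to D_0^\times,\qquad\rho(g_i)=x_i,\qquad\rho(\ell)=y^\ell\quad
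(\ell\in\pi_1(G)).
\]
Each $\rho(g)$ is a scalar multiple of the monomial $x^{\pi(g)}$, so that
\begin{equation}\label{weight}
\delta_\xi\,\rho(g)=\xi(\pi(g))\,\rho(g).
\end{equation}
Let $E$ be the local system with fiber $D_0$ on which $g$ acts by left multiplication
by $\rho(g)$. Let $E^\vee$ be its $D_0$-linear dual. Define correspondences
\[
\Phi_z=(P_u,E^\vee)\subset X^-\times T_u,\qquad
\Psi_z=(P_u,E)\subset T_u^-\times X .
\]
Their holonomy along the fibers is scalar. By Section \ref{sec:vertical} they are
branes with $b=0$, and their potentials are $-W(z)$ and $W(z)$.

\begin{lemma}\label{summand}
The brane $\Pi_z$ is a direct summand of $\Psi_z\circ\Phi_z$.
\end{lemma}

\begin{proof}
The composition is $\Pi_u$, with $b=0$ and with local system
$E\otimes_{D_0}E^\vee$. An element $(g,\ell)$ of $\pi_1(P_u\times G)$ acts on its
fiber $D_0$ by
\[
f\mapsto y^\ell\,\rho(g)*f*\rho(g)^{-1}.
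\]
Since $\tau$ is a trace, the decomposition $D_0=\Lambda_0\oplus\ker(\tau|_{D_0})$ is
invariant. The first summand is the local system of $\Pi_z$.
\end{proof}

\begin{proposition}\label{reduction}
If $(\sigma_u,B_z)$ is generic, then $\Phi_z\circ L\cong0$ as a $D$-brane for every
brane $L$ in $X$.
\end{proposition}

\begin{proof}
Write $\bar L=\Phi_z\circ L$. Let $K_1,\dots,K_4$ and $\cC$ be as in Section
\ref{sec:torus}, for $\sigma=\sigma_u$. We claim that each $CF^\bullet(\bar L,K_i)$ is
contractible over $D$. If $w(\bar L)\neq0$, this holds because the potentials differ.
Suppose that $w(\bar L)=0$. By Theorem \ref{fukaya}(b) we must show that the
$\cC\otimes D$-module
\[
\cM=CF^\bullet(L,\Phi_z,-)
\]
is acyclic. We may assume that $L$ is transverse to each $\widehat K_i$. Then
$\cM(K_i)$ is finite-dimensional over $D$.

We check that $\cM$ is equivariant. Each quilt contributing to its operations has a
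patch mapping to $T$. This patch is a disk, whose boundary consists of the seam and of
arcs on the $K_i$. So for a local system $U$ on $T$, parallel transport along the seam
equals parallel transport along the concatenation of those arcs. Twisting the
coefficients on the seam by $U_\xi$ therefore gives the same self-extension of $\cM$ as
twisting all the objects of $\cC$ by $U_{\pm\xi}$. The class of this extension is
$\pm(\alpha(\xi)\otimes1)_\cM$.

On the other hand, let $D^\xi$ be the $D$-bimodule $D[\varepsilon]/\varepsilon^2$, with
the left action twisted by $1+\varepsilon\delta_\xi$. It is the self-extension of $D$
with class $[\delta_\xi]$. By \eqref{weight}, after inverting $q$,
\[
E\otimes U_\xi\cong E\otimes_DD^\xi
\]
as self-extensions of $E$. So the same extension of $\cM$ is $\cM\otimes_DD^\xi$,
whose class is $\pm(1\otimes[\delta_\xi])_\cM$. Thus $\cM$ is equivariant, and Theorem
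\ref{vanishing} proves the claim.

Now consider the module $C\mapsto CF^\bullet(\bar L,C,\bar L)$ on correspondences from
$T_u$ to itself. By Theorem \ref{fukaya}(d), its value on $K_i\times K_j$ is the tensor
product over $D$ of $CF^\bullet(\bar L,K_i)$ and $CF^\bullet(K_j,\bar L)$, which is
acyclic. By Theorem \ref{as}, its value on $\Delta_T$ is acyclic too. That value
computes the $D$-linear Floer cohomology $HF^\bullet(\bar L,\bar L)$.
\end{proof}

\subsection{Vanishing for the blowup}\label{sec:vanish}

\begin{proof}[Proof of Theorem \ref{main}]
Let all five factors $F_a$ be blown up, so that $\dim X=24$. We first check that
$(\sigma_u,B_z)$ is generic for every critical point $z$. Let $v\in H^2(T;\C)$ satisfy
$v\wedge B_z=0$ and $v\wedge\sigma_u=0$. The $\beta_a$ are linearly independent over
$\C$ by Lemma \ref{critical}. So \eqref{bz} gives $v\wedge c_a=0$ for all $a$. By
\eqref{sigmau}, the classes $c_1,\dots,c_5,\sigma_u$ span $H^2(T;\C)$. Hence $v=0$.

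Let $L$ be a brane in $X$, and let $L'$ be a generic Hamiltonian perturbation of $L$.
For a correspondence $C$ from $X$ to itself with potential zero, put
\[
Q(C)=HF^\bullet(L,C,L').
\]
By Theorem \ref{fukaya}(c) and Proposition \ref{reduction},
\[
(\Psi_z\circ\Phi_z)\circ L\cong\Psi_z\circ(\Phi_z\circ L)\cong0 .
\]
So $Q(\Psi_z\circ\Phi_z)=0$, and Lemma \ref{summand} gives $Q(\Pi_z)=0$. A unipotent
local system $U$ has a finite filtration with trivial quotients, and this filters the
Floer complex. So $Q(\Pi_z\otimes U)=0$ as well. The functor $Q$ is the cohomology of
an $A_\infty$ module, so it vanishes on everything that these branes split-generate.
By Proposition \ref{diagonal},
\[
HF^\bullet(L,L)\cong Q(\Delta_X)=0 .
\]
Finally, multiply $\omega$ by a positive integer to make its class integral. This
changes Floer theory only by a substitution $q\mapsto q^k$. A category whose objects
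are all zero has zero Hochschild homology and cohomology, which gives the remaining
assertions.
\end{proof}

\subsection{Branes before the blowup}\label{sec:before}

\begin{proof}[Proof of Theorem \ref{blowup}]
Let $F_1,\dots,F_4$ be blown up. Let $Y$ be the bundle with $F_5=\CP^2$, and let
$Z\subset Y$ be the bundle with $F_5$ a point. For rational
$\eps_5<\min(\eps_1,\dots,\eps_4)$, the $\eps_5$-blowup of $Y$ along $Z$ is the
manifold treated in Section \ref{sec:vanish}. This proves (b).

For (a), let $z=q^uy$ be any critical point for $Y$ or for $Z$. The forms
$c_1,\dots,c_4$ vanish on every plane spanned by $e_1$ and a vector in
$\Q e_2+\Q e_3$. At least one such plane is Lagrangian for $\sigma_u$, since this is a
single rational linear condition on the second vector. Let $K$ be the corresponding
subtorus. By \eqref{bz} we have $B_z|_K=0$. So the local system $y$ on the fibers
extends to a rank one local system of $\Lambda_0$-modules on $\widehat K$, which makes
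$\widehat K$ an embedded brane. By Lemma \ref{local}(b) there is a unital homomorphism
\[
HF^\bullet(\widehat K,\widehat K)\to HF^\bullet(O_z,O_z).
\]
The target is non-zero, and hence so is the source.

For (c), the manifold $Y$ is obtained by four blowups from the bundle $X_0$ with fiber
$(\CP^2)^5$. For $X_0$ every $B_z$ vanishes. We may therefore replace $D$ by $\Lambda$
and set $\rho(g_i)=1$. Then
\[
\Pi_z\otimes U\cong(\Psi_z\otimes U)\circ\Delta_T\circ\Phi_z .
\]
By Theorems \ref{as} and \ref{fukaya}, this brane is split-generated by products of
branes supported on the embedded Lagrangians $\widehat K_i$. By Proposition
\ref{diagonal}, so is the diagonal of $X_0$.
\end{proof}

\end{document}
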